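\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,amsfonts}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The optimal $L_p$--$L_1$ Khintchine inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constant in the Khintchine inequality between the $p$th and the first moment for every $p>1$. It is given by the sum of two signs for $p\le 4$ and by the Gaussian limit for $p\ge5$. In between it is attained by sums of an even number of signs with equal weights, and this number tends to infinity as $p\to5$. Our bound on the $p$th moment comes from counting the degrees of freedom of the sequence of even moments.
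\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Comparison of moments of sums of random signs is a basic tool in probability and in Banach space theory. Let $\e_1,\e_2,\ldots$ be independent symmetric signs. A \emph{Rademacher sum} is a finite sum $S=\sum_i a_i\e_i$ with real coefficients. We write $\|S\|_p=(\E|S|^p)^{1/p}$ and $\gamma_p=\|G\|_p$, where $G$ is a standard Gaussian random variable. The inequality
\[
\|S\|_p\le C_{p,q}\|S\|_q,\qquad p>q>0,
\]
goes back to Khintchine \cite{K23} and Littlewood \cite{L30}. We denote by $C_{p,q}$ the best constant valid for all Rademacher sums.

Szarek \cite{S76} confirmed Littlewood's conjecture that $C_{2,1}=\sqrt2$, see also \cite{LO94,TT26} for other proofs. Haagerup \cite{H81} completed the determination of the constants in which one exponent equals $2$. Nayar and Oleszkiewicz \cite{NO12} proved that $C_{p,q}=\gamma_p/\gamma_q$ for even $p$ and $q$, see also \cite{HNT23}. More recently Bara\'nski, Murawski, Nayar and Oleszkiewicz \cite{BMNO25} showed that $C_{p,4}=\gamma_p/\gamma_4$ for $p\ge4$, and Gao and Qian \cite{GQ26} found the corresponding constants for a fixed number of summands when $p\ge5$. In all of the dimension-free results above the extremal distribution is either Gaussian or that of $\e_1+\e_2$, see the foreword of \cite{CS26}.

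We consider the case $q=1$. Szarek's theorem and H\"older's inequality give $C_{p,1}=2^{1-1/p}$ for $p\le2$. For $p>2$ the above results give $\sqrt{\pi/2}\,\gamma_p\le C_{p,1}\le\sqrt2\,\gamma_p$, but as far as we know the value of $C_{p,1}$ has not been published for any such $p$. Let
\[
B_n=\frac{\e_1+\ldots+\e_n}{\sqrt n},\qquad K_p=\sup_{n\ \mathrm{even}}\frac{\|B_n\|_p}{\|B_n\|_1}.
\]
By the central limit theorem $C_{p,1}\ge K_p\ge\gamma_p/\gamma_1$.

\begin{theorem}\label{thm:main}
For every $p>1$ we have $C_{p,1}=K_p$. Moreover,
\[
C_{p,1}=2^{1-1/p}\quad\textrm{for } 1<p\le4,\qquad C_{p,1}=\gamma_p/\gamma_1\quad\textrm{for } p\ge5.
\]
\end{theorem}

\noindent The proof also gives $C_{p,q}=2^{1/q-1/p}$ whenever $0<q\le1$ and $q<p\le4$.

Between $4$ and $5$ the two familiar candidates do not suffice. For $p=9/2$ the ratio $\|\cdot\|_p/\|\cdot\|_1$ is about $1.714$ for $B_2$, about $1.735$ for $G$ and about $1.742$ for $B_4$. Our second theorem shows that the extremiser changes infinitely many times and that the threshold $5$ is exact.

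\begin{theorem}\label{thm:cascade}
For $4\le p<5$ we have
\[
K_p\ge\frac{\gamma_p}{\gamma_1}\exp\left(\frac{5}{384}(5-p)^2\right).
\]
For these $p$ the supremum defining $K_p$ is attained, and the smallest $n$ attaining it tends to infinity as $p\to5$.
\end{theorem}

The number $5$ can be read off from the first order expansions. For large even $n$ the ratio $\|B_n\|_1/\gamma_1$ is close to $1-\frac1{4n}$, whereas $\|B_n\|_p/\gamma_p$ is close to $1-\frac{p-2}{12n}$. The first order terms cancel at $p=5$. We therefore need an upper bound on $\|S\|_p$ which has the exact first order term and an explicit remainder of the second order, for arbitrary coefficients.

We obtain it by the method of discrete degrees of freedom of Jakimiuk, Murawski, Nayar and S\l obodianiuk \cite{JMNS22}, which originates in the work of Fradelizi and Gu\'edon \cite{FG06}. A sequence admitting more independent two-sided perturbations than there are linear constraints is not an extreme point, and so it can be discarded when a linear functional is optimised. In \cite{JMNS22} this is applied to ultra-log-concave sequences with two constraints. The normalised even moments of $S$ form an ultra-log-concave sequence \cite{NO12} whose generating function has only real zeros \cite{HNT23}, and the characteristic function of $S$ at a given point is a linear functional of this sequence. We count degrees of freedom within this smaller class, where only binomial sequences survive.

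The first moment is estimated in two ways. Near a vector with equal coefficients we use a conditioning argument. Away from such vectors we find a deficit in Haagerup's Fourier-analytic bound. Divisions of this kind are familiar from the work on stability of Szarek's inequality \cite{DDS16,ENT24}, where there is a single extremiser. Here all the sums $B_n$ have to be treated at once.

Section \ref{sec:2} contains the count of degrees of freedom and the resulting moment bounds. Theorem \ref{thm:main} is proved in Section \ref{sec:3}. That proof uses Theorem \ref{thm:cascade}, which is derived in Section \ref{sec:4} from the results of Section \ref{sec:2} alone.

\section{Degrees of freedom and moments}\label{sec:2}

Fix an integer $m\ge3$ and $\beta>0$. Let $\mc R_\beta$ be the set of sequences $(c_0,\ldots,c_m)$ such that
\[
\sum_{k=0}^m c_kz^k=c_0\prod_{j=1}^m(1+b_jz),\qquad c_0>0,\quad 0\le b_j\le\beta .
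\]
By Newton's inequalities these sequences are ultra-log-concave, that is, $k!c_k$ is log-concave. As in \cite{JMNS22}, a sequence $c\in\mc R_\beta$ has $d$ \emph{degrees of freedom} if there are linearly independent sequences $q_1,\ldots,q_d$ such that $c+\sum_i\delta_iq_i\in\mc R_\beta$ whenever all $|\delta_i|$ are small enough. For sums of Bernoulli variables the conclusion of the next lemma is due to Hoeffding \cite{H56}.

\begin{lemma}\label{lem:dof}
Suppose that $\mc A=\{c\in\mc R_\beta:\ c_0=c_1=1\}$ is non-empty. Then every affine functional attains its minimum on $\mc A$ at a sequence for which either $\max_jb_j=\beta$ or $\sum_kc_kz^k=(1+z/N)^N$ for some integer $N>1/\beta$.
\end{lemma}

\begin{proof}
The set $\mc A$ is compact, so the minimum is attained at an extreme point $c$ of its convex hull, and $c\in\mc A$. Suppose that $c$ is of neither of the two types. Since $\sum_jb_j=1$, two of the numbers $b_j$, say $b$ and $b'$, are distinct and lie in $(0,\beta)$. Write $\sum_kc_kz^k=(1+bz)(1+b'z)Q(z)$. After a small change of its three coefficients the quadratic factor still has two real roots in $(-\infty,-1/\beta)$. Hence $c$ has three degrees of freedom, given by the coefficients of $Q$, $zQ$ and $z^2Q$. There are only two linear constraints, so $c$ is the midpoint of a non-trivial segment in $\mc A$. This is a contradiction.
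\end{proof}

\begin{lemma}\label{lem:env}
Let $b_1,b_2,\ldots\ge0$ sum up to one and let $\sigma_k=\sum_jb_j^k$. Define $\Phi(\tau)=\prod_j(1-b_j\tau)$ and
\[
L(\tau)=e^{-\tau}\left(1-\tfrac12\sigma_2\tau^2-\sigma_3\Theta(\tau)\right),\qquad \Theta(\tau)=\int_0^\tau u(e^u-1)\dd u .
\]
Then $\Phi(\tau)\ge L(\tau)$ for $0\le\tau\le4$ and $\max(\Phi(\tau),0)\ge L(\tau)$ for $\tau>4$.
\end{lemma}

\begin{proof}
By approximation we can assume that there are finitely many $b_j$. Let $c_k$ be the coefficients of $\prod_j(1+b_jz)$. We have
\[
\Phi(\tau)=\sum_kc_k(-\tau)^k,\qquad \sigma_2=1-2c_2,\qquad \sigma_3=1-3c_2+3c_3,
\]
so for fixed $\tau$ the difference $\Phi(\tau)-L(\tau)$ is an affine functional of $c$.

We first check that it is nonnegative for the polynomial $(1+z/N)^N$ if $\tau\le\max(4,N)$. Here $\sigma_2=1/N$, $\sigma_3=1/N^2$ and
\[
e^\tau\left(1-\frac\tau N\right)^N=1-\frac1N\int_0^\tau ue^u\left(1-\frac uN\right)^{N-1}\dd u .
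\]
It is thus enough to have $e^u(1-u/N)^{N-1}\le1+(e^u-1)/N$. For $u\le N$ the left hand side is at most $e^{u/N}$, and we use convexity of the exponential function. For $N<u\le4$ there is equality if $N=1$, the left hand side is negative if $N=2$, and it is at most $e^u/9$ if $N=3$.

For $\tau\le4$ we now apply Lemma \ref{lem:dof} with $\beta=1$, noting that $\max_jb_j=1$ is the binomial case $N=1$. Let $\tau>4$, so that $\Theta(\tau)\ge\tau^3/3+\tau^4/8\ge\tau^3/2$. If $\max_jb_j\ge1/\tau$, then $\sigma_k\ge\tau^{-k}$ and hence $L(\tau)\le0$. Otherwise we apply Lemma \ref{lem:dof} with $\beta=1/\tau$. A minimiser of the first type has $\Phi(\tau)=0\ge L(\tau)$, and one of the second type has $N>\tau$.
\end{proof}

From now on $S=\sum_ia_i\e_i$, where $a_1\ge a_2\ge\ldots>0$ and $\sum_ia_i^2=1$. Let $\vp(t)=\prod_i\cos(a_it)$ be its characteristic function and $\vp_-=\max(-\vp,0)$. We put
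\[
v_i=a_i^2,\qquad \kappa=\sum_iv_i^2,\qquad \lambda=\sum_iv_i^3,\qquad V=\lambda-\kappa^2,\qquad \nu=\int_0^\infty\frac{\vp_-(t)}{t^2}\dd t .
\]
Note that $V\ge0$, $\kappa\le v_1$ and $\lambda\le v_1\kappa$. The product formula for the cosine gives $\vp(t)=\Phi(t^2/2)$, where the $b_j$ run over the numbers $8v_i/(\pi^2(2k-1)^2)$, $k\ge1$. They sum up to one and
\[
\sigma_2=\tfrac23\kappa,\qquad \sigma_3=\tfrac8{15}\lambda .
\]

For $4\le p\le6$ we shall write
\[
s=\frac p2=2+y,\qquad A=\frac{s(s-1)}3=\frac{p(p-2)}{12},\qquad (s)_k=s(s-1)\cdots(s-k+1).
\]
If $4<p<6$ and $Tg$ is the Taylor polynomial of $g$ of degree two at the origin, let
\[
\mc M(g)=\frac1{\Gamma(-s)}\int_0^\infty(g(\tau)-Tg(\tau))\tau^{-s-1}\dd\tau .
\]
The functional $\mc M$ vanishes on quadratic polynomials and $\mc M(\tau^ke^{-\tau})=\Gamma(k-s)/\Gamma(-s)=(-1)^k(s)_k$. By scaling, $\mc M(\cos(u\sqrt{2\tau}))$ is a constant multiple of $|u|^p$, and the constant is found by averaging over a Gaussian $u$. Hence
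\begin{equation}\label{eq:repr}
\frac{\E|S|^p}{\gamma_p^p}=\mc M(\Phi).
\end{equation}
We shall also use the fact that $\Gamma(-s)<0$ and
\begin{equation}\label{eq:gamma}
\frac1{|\Gamma(-s)|}=\frac{y(1-y^2)(2+y)}{\Gamma(2-y)}\le\frac{0.385\cdot3}{0.885}<\sqrt2 .
\end{equation}

\begin{lemma}\label{lem:mom}
For $4\le p\le6$ we have
\[
\frac{\E|S|^p}{\gamma_p^p}\le1-A\kappa+\left(\frac45A-\frac8{15}\right)\lambda+\frac\nu2 .
\]
\end{lemma}

\begin{proof}
By continuity we can assume $4<p<6$. The functions $\Phi$ and $L$ have the same Taylor polynomial of degree two, and $\Phi\ge L-\Phi_-\1_{(4,\infty)}$ by Lemma \ref{lem:env}. Therefore
\[
\mc M(\Phi)\le\mc M(L)+\sqrt2\cdot4^{-3/2}\int_0^\infty\Phi_-(\tau)\tau^{-3/2}\dd\tau=\mc M(L)+\frac\nu2 .
\]
Since $e^{-\tau}\Theta(\tau)=\tau-1+e^{-\tau}-\frac12\tau^2e^{-\tau}$, we get $\mc M(L)=1-\frac32A\sigma_2+(\frac32A-1)\sigma_3$.
\end{proof}

We now put this bound in the form in which it will be used. Let
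\[
D_p(\kappa)=\frac{5-p}{12}\kappa-\frac{\kappa^2}{40}\quad\textrm{for }4\le p\le5,\qquad D_p(\kappa)=0\quad\textrm{for }p>5 .
\]

\begin{lemma}\label{lem:upper}
If $p\ge4$ and $v_1\le\frac47$, then
\[
\frac{\|S\|_p}{\gamma_p}\le e^{-\kappa/4+D_p(\kappa)}\left(1+\frac V5+\nu\right).
\]
\end{lemma}

\begin{proof}
The function $\omega(z)=e^{-z}-1+z=z^2\int_0^1(1-u)e^{-zu}\dd u$ is increasing on $[0,\infty)$, and $\omega(z)\ge\frac12z^2e^{-z/3}$ by Jensen's inequality.

\smallskip
\noindent\emph{Case 1.} Let $4\le p\le5$ and $c=\frac45A-\frac8{15}$. Then $A\kappa\le\frac57$ and $0\le c/p\le\frac7{75}$. Put $Q=\exp(-A\kappa-\kappa^2/8)$. We have
\[
Q\ge1-A\kappa-\frac{\kappa^2}8+\omega(A\kappa)\ge1-A\kappa+\left(0.394A^2-\frac18\right)\kappa^2\ge1-A\kappa+c\kappa^2,
\]
because $0.394A^2-\frac45A+\frac{49}{120}$ has negative discriminant. By Lemma \ref{lem:mom},
\[
\frac{\|S\|_p}{\gamma_p}\le\left(Q+cV+\frac\nu2\right)^{1/p}\le Q^{1/p}\left(1+\frac{cV+\nu/2}{pQ}\right).
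\]
It remains to note that $Q^{1/p}\le e^{-\kappa/4+D_p(\kappa)}$, that $1/Q\le e^{37/49}<2.13$ and that $\frac7{75}\cdot2.13<\frac15$.

\smallskip
\noindent\emph{Case 2.} Let $5<p\le6$. We have $A-\frac54=\frac1{12}(p-5)(p+3)$ and $A-\frac p4=\frac1{12}(p-5)p$. As $\lambda\le\frac47\kappa$, this gives $\frac45(A-\frac54)\lambda\le(A-\frac p4)\kappa$. Thus by Lemma \ref{lem:mom}
\[
\frac{\E|S|^p}{\gamma_p^p}\le1-\frac{p\kappa}4+\frac7{15}\lambda+\frac\nu2\le e^{-p\kappa/4}+\frac7{15}V+\frac\nu2,
\]
where we used $\omega(p\kappa/4)\ge\frac{25}{32}e^{-2/7}\kappa^2\ge\frac7{15}\kappa^2$. We finish as in Case 1 with $Q=e^{-p\kappa/4}$, since $1/(pQ)\le e^{p/7}/p\le e^{5/7}/5<\frac37$.

\smallskip
\noindent\emph{Case 3.} Let $p>6$. We use two known facts. First, for $p\ge5$ one has $\|S\|_p\le\|Y\|_p$, where $Y=\kappa^{1/4}+(1-\sqrt\kappa)^{1/2}G$. This is \cite[Theorem 1.2]{GQ26}, which is based on \cite{BMNO25}. Second, $\|u+G\|_p/\|u+G\|_6\le\gamma_p/\gamma_6$ for all $u\in\R$, see \cite[Section 3]{BMNO25}. Together they give
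\[
\left(\frac{\|S\|_p}{\gamma_p}\right)^6\le\frac{\E Y^6}{15}=1-2\kappa+\frac{16}{15}\kappa^{3/2}\le1-\frac32\kappa+\frac{128}{225}\kappa^2\le e^{-3\kappa/2}.
\]
Here we used the AM-GM inequality and $\omega(3\kappa/2)\ge\frac98e^{-2/7}\kappa^2$.
\end{proof}

Finally, we recall from Haagerup's paper \cite{H81} the formulas
\begin{equation}\label{eq:L1}
\frac{\E|S|}{\gamma_1}=\sqrt{\frac2\pi}\int_0^\infty\frac{1-\vp(t)}{t^2}\dd t
\end{equation}
and
\[
f(v):=\sqrt{\frac2\pi}\int_0^\infty\frac{1-|\cos(\sqrt v\,t)|^{1/v}}{t^2}\dd t=\sqrt{2v}\,\frac{\Gamma(\frac1{2v}+\frac12)}{\Gamma(\frac1{2v})},\qquad v>0.
\]
In particular $\E|B_n|=\gamma_1f(1/n)$ for even $n$. The integral formula for the digamma function gives $\log f(v)=-\int_0^\infty e^{-t/(2v)}\frac{\tanh(t/4)}{2t}\dd t$. Since $u-u^3/3\le\tanh u\le u$, we obtain
\begin{equation}\label{eq:f}
-\frac v4\le\log f(v)\le-\frac v4+\frac{v^3}{24}.
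\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:3}

\noindent\emph{Step 1.} In Steps 1--6 we assume that $p\ge4$. Let $M=K_p$ for $p<5$ and $M=\gamma_p/\gamma_1$ for $p\ge5$. We shall prove that
\begin{equation}\label{eq:goal}
\|S\|_p\le M\,\E|S| .
\end{equation}
As $\gamma_p/\gamma_1\le M\le K_p\le C_{p,1}$, this gives $C_{p,1}=K_p=M$.

Suppose first that $v_1>\frac47$. Using $C_{p,4}=\gamma_p/\gamma_4$ from \cite{BMNO25} and $\E|S|\ge a_1$, we get
\[
\left(\frac{\|S\|_p}{\gamma_p}\right)^4\le\frac{\E S^4}{3}=1-\frac23\kappa\le1-\frac23v_1^2\le\frac{\pi^2}4v_1^2\le\left(\frac{\E|S|}{\gamma_1}\right)^4 .
\]
We can therefore assume that $v_1\le\frac47$. For $N$ not exceeding the number of summands put
\begin{equation}\label{eq:ade}
\alpha=\frac{a_1+\ldots+a_N}N,\qquad \delta=\sum_{i\le N}(a_i-\alpha)^2,\qquad \eta=\sum_{i>N}a_i^2 .
\end{equation}
We call $S$ \emph{almost flat} if $\delta+\eta\le\frac35\alpha^2$ for some $N\ge2$. Such sums are treated in Steps 2 and 3, and the remaining ones in Steps 4--6.

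\medskip
\noindent\emph{Step 2.} We estimate the effect of adding an independent Gaussian variable to $B_n$. Let $k_2=2.05$ and $k_n=\frac53$ for $n\ge4$.

\smallskip
\noindent\emph{Claim 1.} For even $n$ and $0\le u\le\frac3{10}$ we have
\[
\|B_n+\sqrt u\,G\|_p^2\le M^2(\E|B_n|)^2(1+k_nu).
\]

\begin{proof}[Proof of Claim 1]
Let $p<5$ and $m_q(u)=\E|B_n+\sqrt u\,G|^q$. We have $m_q'=\frac12q(q-1)m_{q-2}$ for $q\ge4$. The ratio $m_q/m_{q-2}$ is non-decreasing in $q$ by log-convexity of moments. Thus
\[
\frac2p(\log m_p)'=(p-1)\frac{m_{p-2}}{m_p}\le4\frac{m_2}{m_4}=\frac23(\log m_4)'.
\]
Since $\|B_n\|_p\le M\E|B_n|$, it suffices to check that $(m_4(u)/m_4(0))^2\le(1+k_nu)^3$. As $m_4(u)=3(1+u)^2-2/n$, the ratio $m_4(u)/m_4(0)$ equals $1+3u+1.5u^2$ for $n=2$ and is at most $1+2.4u+1.2u^2$ for $n\ge4$. For $u\le\frac3{10}$ we indeed have
\begin{align*}
(1+2.05u)^3-(1+3u+1.5u^2)^2&\ge0.15u+0.6u^2-0.39u^3-2.25u^4\ge0,\\
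(1+\tfrac53u)^3-(1+2.4u+1.2u^2)^2&\ge0.2u-1.14u^3-1.44u^4\ge0 .
\end{align*}

Let now $p\ge5$, $v=1/n$ and $r=1/(1+u)$. We apply Lemma \ref{lem:upper} to $\sqrt r(B_n+\sqrt u\,B_l')$, where $B_l'$ is an independent copy of $B_l$ and $l$ is even, so that $\nu=0$. As $l\to\infty$ we have $\kappa\to r^2v$ and $V\to r^3v^2(1-r)$. Using $1-r^2\le2(1-r)$ and $1-r\le\log(1+u)$ we get
\[
\|B_n+\sqrt u\,G\|_p^2\le\gamma_p^2(1+u)\exp\left(-\frac{r^2v}2+\frac25v^2(1-r)\right)\le\gamma_p^2e^{-v/2}(1+u)^{1+v+2v^2/5}.
\]
By \eqref{eq:f} we have $\gamma_pe^{-v/4}\le M\E|B_n|$. The last exponent equals $1.6$ for $n=2$ and is less than $1.5$ for $n\ge4$. To finish we use $(1+u)^{1.6}\le1+1.6u+0.48u^2$ and $(1+u)^{1.5}\le1+1.5u+0.375u^2$.
\end{proof}

\noindent\emph{Step 3.} Let $S$ be almost flat, with $N$ as in the definition. In this step we rescale $S$ so that $\alpha=N^{-1/2}$. Then
\begin{equation}\label{eq:triangle}
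\delta\ge0,\qquad\eta\ge0,\qquad\delta+\eta\le\frac3{5N}.
\end{equation}
Let $n$ be the even number in $\{N,N+1\}$. For $p\ge3$ the function $(v_i)\mapsto\E|\sum_i\sqrt{v_i}\e_i|^p$ is Schur-concave, see \cite{E70,K88}. We spread the variance $1+\delta$ of the first $N$ summands evenly over $n$ signs, and the variance $\eta$ of the others over more and more signs. Together with Claim 1 this gives
\begin{equation}\label{eq:near}
\|S\|_p^2\le\|\sqrt{1+\delta}\,B_n+\sqrt\eta\,G\|_p^2\le M^2(\E|B_n|)^2(1+\delta+k_n\eta).
\end{equation}
Let $T=\e_1+\ldots+\e_N$. By exchangeability $\E(S\,|\,T)=B_N$.

\smallskip
\noindent\emph{Case 1.} Let $N$ be odd, so that $n\ge4$. Since $|T|\ge1$, we have $\E|T+\e_{N+1}|=\E|T|$. Jensen's inequality gives
\[
(\E|S|)^2\ge(\E|B_N|)^2=\left(1+\frac1N\right)(\E|B_n|)^2 .
\]
As $\delta+\frac53\eta\le\frac1N$, inequality \eqref{eq:goal} follows from \eqref{eq:near}.

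\smallskip
\noindent\emph{Case 2.} Let $N=n$ be even. We apply Jensen's inequality only on the event $T\ne0$. Since $\E|T|=N\,\PP(T=0)$, we get
\[
\E|S|\ge\E|B_N|\left(1+\frac h{\sqrt N}\right),\qquad h=\E(|S|\,|\,T=0).
\]
The conditional law of $\e_1,\ldots,\e_N$ can be generated in the standard way, by choosing a uniformly random perfect matching of $\{1,\ldots,N\}$ and giving the two elements of each pair opposite random signs. Given the matching, $S$ is a Rademacher sum of variance $Z+\eta$, where $Z$ is the sum of $(a_i-a_j)^2$ over the matched pairs. We have $0\le Z\le2\delta$ and $\E Z=\frac N{N-1}\delta\ge\delta$. We use Szarek's inequality and bound the square root from below by its chord to get
\[
h\ge\frac1{\sqrt2}\E\sqrt{Z+\eta}\ge\frac{\sqrt\eta+\sqrt{2\delta+\eta}}{2\sqrt2}\ge\sqrt{\frac\eta2}.
\]
In view of \eqref{eq:near} it remains to show that
\[
\delta+k_N\eta\le\frac{\sqrt\eta+\sqrt{2\delta+\eta}}{\sqrt{2N}}+\frac\eta{2N}.
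\]
The left hand side is linear in $(\delta,\eta)$ and the right hand side is concave, so it suffices to check the vertices of the triangle \eqref{eq:triangle}. At the origin there is equality. The other two vertices give
\[
0.6\le\sqrt{0.6}\qquad\textrm{and}\qquad0.6\,k_N\le\sqrt{1.2}+\frac{0.3}N .
\]
The latter holds since $\sqrt{1.2}>1.09$, $0.6\,k_2=1.23$ and $0.6\,k_N=1$ for $N\ge4$.

\medskip
\noindent\emph{Step 4.} Assume now that $S$ is not almost flat. We return to the normalisation $\sum_iv_i=1$ and show that $\vp$ is small around the point $\pi/a_1$.

\smallskip
\noindent\emph{Claim 2.} For $\frac\pi2<a_1t\le\frac{3\pi}2$ we have $|\vp(t)|\le0.103$.

\begin{proof}[Proof of Claim 2]
Let $b=\pi/t$ and let $N\ge1$ be the number of indices with $a_i>b/2$. Then $|a_i-b|t\le\frac\pi2$ for $i\le N$ and $a_it\le\frac\pi2$ for $i>N$. Recall that $\cos u\le e^{-u^2/2}$ for $|u|\le\frac\pi2$. With the notation \eqref{eq:ade} we obtain
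\[
|\vp(t)|\le\exp\left(-\frac{t^2}2\left(\delta+\eta+N(\alpha-b)^2\right)\right).
\]
If $N\ge2$, the inner bracket is at least $\frac35\alpha^2+2(\alpha-b)^2\ge\frac6{13}b^2$. Thus $|\vp(t)|\le e^{-3\pi^2/13}<0.103$.

If $N=1$, then $\eta=1-v_1\ge\frac34v_1$. Write $a_1t=\frac\pi2+w$ with $0<w\le\pi$. Using $\sin w\le we^{-w^2/6}$ and $w^2\ge w-\frac14$, we get
\[
|\vp(t)|\le\sin w\cdot e^{-\frac38(\frac\pi2+w)^2}\le e^{-\frac{3\pi^2}{32}+\frac{13}{96}}\,we^{-(\frac{3\pi}8+\frac{13}{24})w}\le\frac{0.46}{1.7e}<0.1 .\qedhere
\]
\end{proof}

\noindent\emph{Step 5.} We turn Claim 2 into a lower bound on $\E|S|$. Let $I=\{i:\ v_i\ge\frac34v_1\}$.

\smallskip
\noindent\emph{Claim 3.} We have
\[
\frac{\E|S|}{\gamma_1}\ge e^{-\kappa/4}+\frac3{32}\sum_{i\in I}v_i^2+\nu .
\]

\begin{proof}[Proof of Claim 3]
Following \cite{H81}, put $g_i(t)=|\cos(a_it)|^{1/v_i}$, so that $|\vp|=\prod_ig_i^{v_i}$. We write
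\[
1-\vp=\sum_iv_i(1-g_i)+\Big(\sum_iv_ig_i-|\vp|\Big)+2\vp_-
\]
and insert this into \eqref{eq:L1}. The first term contributes $\sum_iv_if(v_i)$, which is at least $e^{-\kappa/4}$ by \eqref{eq:f} and Jensen's inequality. The last term contributes more than $\nu$.

For any numbers $\mu_i\ge1$ the AM-GM inequality gives
\[
\sum_i\frac{v_ig_i}{\mu_i}\ge|\vp|\prod_i\mu_i^{-v_i}\ge|\vp|\Big(1-\sum_iv_i\log\mu_i\Big).
\]
Let $J_i=\{t:\ |t-\pi/a_i|\le\sqrt2\}$. At a point $t$ we choose $\mu_i=7$ if $i\in I$ and $t\in J_i$, and $\mu_i=1$ otherwise. Then
\begin{equation}\label{eq:deficit}
\sum_iv_ig_i-|\vp|\ge\sum_{i\in I}v_i\left(\frac67g_i-|\vp|\log7\right)\1_{J_i}.
\end{equation}
For $i\in I$ and $t\in J_i$ we have
\[
\frac\pi2<\pi-\sqrt{\frac87}\le a_1t\le\frac{2\pi}{\sqrt3}+\sqrt{\frac87}<\frac{3\pi}2,
\]
so Claim 2 applies.

Next, $\cos(a_iu)=\prod_k(1-b_ku^2/2)$, where $\sum_kb_k=v_i$ and $0<b_k\le8v_i/\pi^2<\frac12$. For $|u|\le\sqrt2$ Bernoulli's inequality gives $1-b_ku^2/2\ge(1-u^2/4)^{2b_k}$, and hence $g_i(\pi/a_i+u)\ge(1-u^2/4)^2$. The bracket in \eqref{eq:deficit} at $t=\pi/a_i+u$ is therefore at least
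\[
\psi(u)=\frac67\left(1-\frac{u^2}4\right)^2-0.103\log7 .
\]
The function $\psi$ is even and positive on $[-\sqrt2,\sqrt2]$. Its integral over this interval equals $2\sqrt2\,(\frac{43}{70}-0.103\log7)>1.17$. By convexity of $t^{-2}$, the $i$th term of \eqref{eq:deficit} contributes to \eqref{eq:L1} at least
\[
\sqrt{\frac2\pi}\cdot v_i\cdot\frac{v_i}{\pi^2}\cdot1.17>\frac3{32}v_i^2 .\qedhere
\]
\end{proof}

\noindent\emph{Step 6.} We check that
\begin{equation}\label{eq:H}
\frac3{32}\sum_{i\in I}v_i^2\ge\frac\lambda5-\frac4{45}\kappa^2=\frac{\kappa^2}9+\frac V5 .
\end{equation}
If $2\in I$, the left hand side is at least $\frac3{32}\cdot\frac{25}{16}v_1^2>\frac9{80}v_1^2$. The right hand side is at most $\frac15v_1\kappa-\frac4{45}\kappa^2\le\frac9{80}v_1^2$. If $2\notin I$, then
\[
\lambda\le v_1^3+\frac34v_1(\kappa-v_1^2)\le\frac17v_1^2+\frac34v_1\kappa .
\]
Maximising over $\kappa$ we see that the right hand side of \eqref{eq:H} is at most $(\frac1{35}+\frac{81}{1280})v_1^2<\frac3{32}v_1^2$.

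Put $W=V/5+\nu$. We have $e^{\kappa^2/9}\le e^{\kappa/4}$ and $e^{\kappa^2/9}-1\le\frac19\kappa^2e^{\kappa/4}$. Thus Claim 3 and \eqref{eq:H} give
\[
\frac{\E|S|}{\gamma_1}\ge e^{-\kappa/4}+\frac{\kappa^2}9+W\ge e^{-\kappa/4+\kappa^2/9}(1+W).
\]
Combining this with Lemma \ref{lem:upper} we arrive at
\[
\frac{\|S\|_p}{\E|S|}\le\frac{\gamma_p}{\gamma_1}\exp\left(D_p(\kappa)-\frac{\kappa^2}9\right).
\]
For $p\ge5$ the exponent is negative and \eqref{eq:goal} follows. For $p<5$ the exponent equals
\[
\frac{5-p}{12}\kappa-\frac{49}{360}\kappa^2\le\frac5{392}(5-p)^2,
\]
and \eqref{eq:goal} follows from Theorem \ref{thm:cascade}. The theorem is now proved for $p\ge4$, apart from the value of $K_4$.

\medskip
\noindent\emph{Step 7.} For even $n$ and $v=1/n$ we have
\[
\left(\frac{\gamma_1}{\gamma_4}\cdot\frac{\|B_n\|_4}{\|B_n\|_1}\right)^4=\frac{1-\frac23v}{f(v)^4}.
\]
For $n=2$ this equals $\frac{32}{3\pi^2}>1.08$. For $n\ge4$ it is by \eqref{eq:f} at most $(1-\frac23v)e^v\le\frac56e^{1/4}<1.08$. Hence $C_{4,1}=K_4=2^{3/4}$.

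By H\"older's inequality the function $t\mapsto\log\|S\|_{1/t}$ is convex. We have just shown that its chord over $[\frac14,1]$ has slope at least $-\log2$. The same is then true for the chord over $[\frac1p,\frac1q]$ if $q\le1$ and $q<p\le4$. This means that $\|S\|_p\le2^{1/q-1/p}\|S\|_q$, and equality holds for $B_2$. Taking $q=1$ completes the proof.

\section{Proof of Theorem \ref{thm:cascade}}\label{sec:4}

\noindent\emph{Step 1.} We keep the notation $p=2s=4+2y$ and put $x=5-p=1-2y\in(0,1]$. Let $n$ be the largest even number not exceeding $4/x$ and let $v=1/n$. Then $n\ge4$ and $\frac32n\ge n+2>4/x$, so
\begin{equation}\label{eq:v}
\frac x4\le v\le\frac{3x}8,\qquad v\le\frac14 .
\end{equation}
Our aim is to show that
\begin{equation}\label{eq:aim}
\frac{\E|B_n|^p}{\gamma_p^p}\ge e^{-Av-Hv^2},\qquad\textrm{where}\quad H=p\left(\frac18-\frac v{24}\right).
\end{equation}
Together with the upper bound in \eqref{eq:f} this gives
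\[
\log\left(\frac{\gamma_1}{\gamma_p}\cdot\frac{\|B_n\|_p}{\|B_n\|_1}\right)\ge\frac{xv}{12}-\frac{v^2}8\ge\frac5{384}x^2,
\]
as required. By concavity the last inequality only has to be checked for $v=\frac x4$ and $v=\frac{3x}8$.

\medskip
\noindent\emph{Step 2.} We claim that
\begin{equation}\label{eq:theta}
\frac{\E|B_n|^p}{\gamma_p^p}\ge1-Av+\theta v^2,\qquad\theta=(s)_3\frac{11+5y}{90}-0.285\,yv-0.345\,y(1-y).
\end{equation}
For $y=0$ this is an equality, so let $y>0$. We use \eqref{eq:repr} with $\Phi(\tau)=\cos^n\sqrt{2v\tau}$. For $|u|\le\frac\pi2$ one has $\cos u\le\exp(-\frac{u^2}2-\frac{u^4}{12}-\frac{u^6}{45})$. Hence for $\sqrt{2v\tau}\le\frac\pi2$
\[
\Phi(\tau)\le e^{-\tau-w}\le U(\tau):=e^{-\tau}\left(1-w+\frac{w^2}2\right),\qquad w=\frac13v\tau^2+\frac8{45}v^2\tau^3 .
\]
The function $U$ is positive and has the same Taylor polynomial of degree two as $\Phi$. Substituting $u=\sqrt{2v\tau}$ in the remaining part of the integral, we get
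\[
\mc M(\Phi)\ge\mc M(U)-R,\qquad R=\frac{2^{s+1}v^s}{|\Gamma(-s)|}\int_{\pi/2}^\infty\frac{\cos^nu}{u^{p+1}}\dd u .
\]

We have
\[
\mc M(U)=1-Av+\left(\frac8{45}(s)_3+\frac1{18}(s)_4\right)v^2-\frac8{135}(s)_5v^3+\frac{32}{2025}(s)_6v^4 .
\]
The coefficient of $v^2$ is the first term of $\theta$. Moreover, $0\le(s)_5=y(1-y^2)(4-y^2)\le4y$ and $(s)_6\ge-3(s)_5$. Since $v\le\frac14$, the sum of the last two terms is at least $-0.285\,yv^3$.

To estimate $R$ we use $\cos^nu\le u-\frac\pi2$, which bounds the integral by $(\pi/2)^{1-p}/(p(p-1))$. By \eqref{eq:gamma},
\[
R\le\frac{32}{3\pi^3}\,y(1-y)v^2\cdot\left(\frac{8v}{\pi^2}\right)^y\cdot\frac{3+3y}{3+2y}\cdot\frac1{\Gamma(2-y)}.
\]
The last three factors are at most $e^{-y}$, $e^{y/3}$ and $e^{y/2}$, respectively. The third bound holds because $\log\Gamma$ is convex and $\Gamma'(2)<\frac12$. Thus $R\le0.345\,y(1-y)v^2$, which proves \eqref{eq:theta}.

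\medskip
\noindent\emph{Step 3.} We deduce \eqref{eq:aim}. For $z\ge0$ we have
\[
e^{-z}\le1-z+\frac{z^2}{2(1+z/3)}.
\]
Indeed, the function $1-\frac23z+\frac16z^2-(1+\frac z3)e^{-z}$ vanishes at the origin together with its first two derivatives, and its third derivative is $\frac z3e^{-z}\ge0$.

Take $z=Av+Hv^2$. Since $z\ge Av$,
\[
(A+Hv)^2\le A^2\left(1+\frac z3\right)+v\left(2AH-\frac{A^3}3+H^2v\right).
\]
We have $0<2H\le1+\frac y2\le\frac54$. Hence $H^2v\le0.098$ and, maximising over $A\ge0$,
\[
2AH-\frac{A^3}3\le\frac23(2H)^{3/2}\le\frac23(1+0.8y).
\]
It follows that
\[
e^{-z}\le1-Av+\left(\frac{A^2}2-H+(0.383+0.267y)v\right)v^2 .
\]
Comparing this with \eqref{eq:theta} and using $\frac p{24}=\frac16+\frac y{12}$, we see that it is enough to prove
\[
(s)_3\frac{11+5y}{90}-\frac{A^2}2+\frac p8-0.345\,y(1-y)-(0.55+0.64y)v\ge0 .
\]
As $y\le\frac12$, the first three terms sum up to
\[
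\frac12+\frac y4-\frac{20+38y+22y^2+4y^3}{90}\ge0.277-0.173y-0.267y^2 .
\]
By \eqref{eq:v} we have $v\le\frac38(1-2y)$, so the whole expression is at least $0.07-0.346y+0.558y^2$. This polynomial has negative discriminant, and \eqref{eq:aim} follows.

\medskip
\noindent\emph{Step 4.} We have shown that $K_p>\gamma_p/\gamma_1$ for $4\le p<5$. Since $\|B_n\|_p/\|B_n\|_1$ converges to $\gamma_p/\gamma_1$, the supremum defining $K_p$ is attained.

Fix now any even $n$. For $B_n$ we have $\kappa=1/n$ and $V=\nu=0$. Lemma \ref{lem:upper} and \eqref{eq:f} give
\[
\frac{\|B_n\|_p}{\|B_n\|_1}\le\frac{\gamma_p}{\gamma_1}\exp\left(\frac{5-p}{12n}-\frac1{40n^2}\right).
\]
If $n$ attains the supremum, the exponent must be positive. Therefore $n>\frac3{10(5-p)}$, which tends to infinity as $p\to5$.

\end{document}
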